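\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\les}{\lesssim}
\newcommand{\pa}{\partial}
\newcommand{\Boxr}{\widetilde{\square}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Hp}{\dot H^{1/2}}
\newcommand{\Hm}{\dot H^{-1/2}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Global solutions of quasilinear wave equations\\ with data in $H^s$, $s>5/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
We prove small data global existence for the Cauchy problem in $\mathbf R^{1+3}$
\begin{equation}\label{cauchy}
\Boxr_{g(\phi)}\phi=0,\qquad \phi|_{t=0}=\phi_0,\quad \pa_t\phi|_{t=0}=\phi_1,
\end{equation}
for compactly supported data in $H^s\times H^{s-1}$, for every $s>5/2$. We also show that the accompanying estimates are false for smaller $s$. Here $\phi$ may be vector valued, $\Boxr_g=g^{\alpha\beta}\pa_\alpha\pa_\beta$, and $g^{\alpha\beta}=g^{\beta\alpha}$ are smooth functions with $g(0)=m=\operatorname{diag}(-1,1,1,1)$.

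In general \eqref{cauchy} violates the null condition, but it satisfies the weak null condition of Lindblad and Rodnianski \cite{LR}. For $-\pa_t^2\phi+c(\phi)^2\triangle\phi=0$, global existence is due to Lindblad \cite{L1} for radial data and to Alinhac \cite{A} for general data. Lindblad \cite{L3} then treated \eqref{cauchy} itself, for data small in $H^{15}\times H^{14}$. Keir \cite{Ke} extended this to a large class of systems, and the asymptotic behavior is described in \cite{DP,Yu,LOY}. All these works use many derivatives of the data.

The local theory needs much less. The energy method works for $s>5/2$ \cite{HKM}, Smith and Tataru \cite{ST} reached $s>2$, and $s=2$ fails \cite{L2}. The only global result at low regularity for \eqref{cauchy} that we know of is that of Zhou and Lei \cite{ZL}, for radial $H^2\times H^1$ data and the model equation above. Local and almost global results for rougher radial data are in \cite{W}. Without symmetry, Zhang and Zhou \cite{ZZ} recently obtained global solutions at the regularity of the energy method for metrics depending on $\pa\phi$, under the classical null condition. Our result is the following. The vector fields $Z$ in it are the translations, rotations, boosts and scaling.

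\begin{theorem}\label{main}
Let $s>5/2$ and $\eta>0$. There are constants $\ve_0>0$ and $C$ with the following property. If $\phi_0,\phi_1$ are supported in $|x|\le1$ and $\|\phi_0\|_{H^s}+\|\phi_1\|_{H^{s-1}}=\ve\le\ve_0$, then \eqref{cauchy} has a unique solution $\phi\in C([0,\infty);H^s)\cap C^1([0,\infty);H^{s-1})$, and
\begin{equation}\label{mainest}
|\pa\phi|\le\frac{C\ve}{1+t},\qquad \|\pa\phi(t)\|_{H^{s-1}}\le C\ve(1+t)^{C\ve},\qquad |\phi|+|Z\phi|\le \frac{C\ve}{(1+t)^{1-\eta}}.
\end{equation}
Higher Sobolev regularity of the data is propagated with no further smallness assumption.
\end{theorem}

For $s=5/2$ the first estimate in \eqref{mainest} fails at $t=0$, since $H^{3/2}\not\subset L^\infty$. Below $5/2$ no polynomial bound survives, even where the problem is locally well posed.

\begin{theorem}\label{growth}
Let $3/2<s<5/2$ and $0<\theta<5/2-s$, and consider $\square\phi=\phi\,(\pa_t-\pa_1)^2\phi$. There are smooth data supported in $|x|\le1$ and tending to $0$ in $H^s\times H^{s-1}$, and times $t_n\to\infty$, with the following property. If the $n$th data have a $C^2$ solution on $[0,t_n]$, then
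$$
\|\pa\phi(t_n)\|_{H^{s-1}}\ge \exp(t_n^{\theta}),\qquad t_n\|\pa\phi(t_n)\|_{L^\infty}\ge t_n^\theta .
$$
\end{theorem}

So the range of $s$ in Theorem \ref{main} is optimal. We do not prove that solutions break down for $2<s\le5/2$, and existence without the bounds \eqref{mainest} is left open in that range.

We now outline the proof. As in Bona and Smith \cite{BS}, we smooth the data at frequency $\mu$. We then apply a {\bf continuity argument} to the whole family $\phi_\mu$, assuming that $Z^I\phi_\mu$ and $\mu\pa_\mu\phi_\mu$ obey the expected bounds in $\Hp$ up to a factor $t^\eta$. This gives {\bf weak decay estimates}. It also shows that at time $t$ the solution is close to a member of the family with $\mu\le t^{1/100}$, for which H\"ormander's asymptotic equation \cite{H} holds with an integrable error.

The {\bf sharp decay estimates} come from integration along characteristics, as in \cite{L1,L3}. We carry this out in the norm of $p$-variation along radial lines, which is not affected by the exponential distortion of the characteristics. The assumption $s>5/2$ allows $p<2$.

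The main step is the {\bf energy estimate for the linearized equation}, which has $\pa^2\phi$ as a potential. In \cite{A,L3} this term is absorbed by a weight and a Poincar\'e inequality, using a pointwise bound for $\pa^2\phi$ that is not available here. We work instead in $\Hp\times\Hm$, a level also used for the linearized equation in the local theory of \cite{AIT}. Our bound for $t\,\pa\phi$ as a multiplier on this space grows like a power of $\log t$, which is too much for Gronwall's lemma. We therefore cut a neighborhood of the light cone into $(\log t)^{p/2}$ causally ordered slabs. In each slab the multiplier norm is small, and passing to the next slab costs a power of $\log t$. The total loss is
$$
\exp\big(C(\log t)^{p/2}\log\log t\big)=t^{o(1)},
$$
because $p<2$. The commutators are then handled by the induction of \cite{L3} on the number of vector fields that are not translations.

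We use the following classical local theory \cite{HKM,T,ST}. For $s>5/2$ the problem is locally well posed in $H^s\times H^{s-1}$, and smooth solutions depend smoothly on parameters. While $|\phi|$ is small,
\begin{equation}\label{classical}
\|\pa\phi(t)\|_{H^{s'-1}}\les\|\pa\phi(0)\|_{H^{s'-1}}\exp\Big(C\int_0^t\|\pa\phi\|_{L^\infty}\,d\tau\Big),\qquad s'\ge s,
\end{equation}
and the solution continues as long as the integral is finite.

By \eqref{classical} we may assume $s=5/2+\sigma$ with $0<\sigma\le1/2$. Put
$$
N=12,\qquad \gamma=\sigma/48,\qquad 1/p=1/2+\gamma,\qquad c_0=\gamma/100 .
$$
A small absolute constant $\beta$ is fixed in Section \ref{nonlinear}. We decrease $\eta$ so that $\eta\le\beta c_0/1000$, and set $\kappa=\eta/400$. The size $\delta$ of the solution is chosen last. Implicit constants may depend on $g$ and on these exponents, but not on $\delta$, $\mu$ or time. The function $\chi$ is a smooth decreasing cutoff, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

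\section{The vector fields, commutators and the asymptotic equation}
Dividing by $-g^{00}$, we may assume that $H=g-m$ satisfies $H^{00}=0$. We move the initial time to $t=4$ and write $x=r\omega$, $u=t-r$. All solutions of \eqref{cauchy} that we use vanish for $u\le1$.

The fields $Z$ are $\pa_\alpha$, $\Omega_{ij}=x_i\pa_j-x_j\pa_i$, $\Omega_{0i}=t\pa_i+x_i\pa_t$ and $S=t\pa_t+r\pa_r$. Let $z(I)$ be the number of factors in $Z^I$ that are not translations. Recall that
\begin{equation}\label{paZ}
\pa_\alpha=\sum_Z c_\alpha^Z\,Z,\qquad\text{where $(t^2-r^2)c_\alpha^Z$ is linear in $(t,x)$.}
\end{equation}
If $\Boxr_g\phi=0$, then the Leibniz rule and the commutation relations give
\begin{equation}\label{commute}
\Boxr_gZ^I\phi=-\!\!\sum_{J+K=I,\ K\ne I}\!\!(Z^JH^{\alpha\beta})\,\pa_\alpha\pa_\beta Z^K\phi
+\!\!\sum_{\substack{|J|+|K|<|I|\\ z(J)+z(K)<z(I)}}\!\! C^I_{JK}\,(Z^JH)\,\pa^2Z^K\phi .
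\end{equation}
The first sum does not contain $\pa_t^2Z^K\phi$, since $H^{00}=0$.

For $u\le t/2$ we use the coordinates $(t,u,\omega)$. Then $\pa_u=-\pa_r$, and $L=t(\pa_t+\pa_r)$ is the derivative in $\log t$. Let $Y$ denote any of $\pa_u$, $L$, $u\pa_u$, $\Omega_{ij}$, and let $z(I)$ count the factors of $Y^I$ other than $\pa_u$. We write $c$ for smooth functions of $(u/t,1/t,\omega)$. This class is preserved by each $Y$. The identities
$$
(t\pm r)(\pa_t\pm\pa_r)=S\pm\omega^i\Omega_{0i},\qquad \pa_t=\pa_u+t^{-1}L,\qquad \pa_i=-\omega_i\pa_u+r^{-1}\omega^j\Omega_{ji}
$$
show that each of the families $Y$, $Z$ is a combination of the other with coefficients $c$. With $\hat\omega=(1,-\omega)$ they also give
\begin{equation}\label{frame}
\pa_\alpha=\hat\omega_\alpha\pa_u+t^{-1}\sum cY,\qquad \square=-2t^{-1}(L+1)\pa_u+t^{-2}\sum_{|I|\le2}cY^I .
\end{equation}
Define $G(\omega)$ by $H^{\alpha\beta}(\phi)\hat\omega_\alpha\hat\omega_\beta=-2G\cdot\phi+O(|\phi|^2)$, and put
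$$
\Phi=t\phi,\qquad U=\pa_u\Phi,\qquad D=L+(G\cdot\Phi)\pa_u .
$$

\begin{lemma}\label{asymptotic}
If $\Boxr_{g(\phi)}\phi=0$, then for $u\le t/2$
\begin{equation}\label{DU}
DU=R,\qquad R=\sum_{|I|\le2}\big(c+c\,tH(\phi)+c\,t^2H_2(\phi)\big)Y^I\phi,
\end{equation}
where $H_2$ is smooth and vanishes to second order at $0$. Moreover $\Psi_I=Y^I\Phi$ satisfies
\begin{equation}\label{DPsi}
D\pa_u\Psi_I=\sum c_{JK}(\omega)\,\Psi_J\,\pa_u^2\Psi_K+R_I .
\end{equation}
Here $R_I$ is a linear combination of $Y^JR$, $|J|\le|I|$. In the sum, $|J|+|K|\le|I|$, $|K|<|I|$ and $z(J)+z(K)\le z(I)$, and $z(K)<z(I)$ if $J$ is empty.
\end{lemma}
\begin{proof}
Insert \eqref{frame} in the equation and multiply by $-t^2/2$ to get \eqref{DU}. With $h=G\cdot\Phi$ it reads $L\pa_u\Phi+h\pa_u^2\Phi=R$. The fields $\pa_u,L,\Omega_{ij}$ commute with $L$ and $\pa_u$, and
$$
(u\pa_u+1)(L\pa_u\Phi+h\pa_u^2\Phi)=D\pa_u(u\pa_u\Phi)+(u\pa_uh-h)\pa_u^2\Phi .
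$$
So \eqref{DPsi} follows by induction. A term with $J$ empty arises only from the last identity or when a rotation falls on $G$.
\end{proof}

\section{Variation norms, multipliers and Sobolev inequalities}
For a function on an interval let $\|f\|_{V^p}=\sup(\sum|f(u_{j+1})-f(u_j)|^p)^{1/p}$, the supremum being over increasing sequences. This is invariant under increasing changes of variable and decreases with $p$. When the interval is split, it is subadditive and its $p$th power is superadditive. It dominates $\sup|f|$ if $f$ vanishes somewhere.

Since $p<2$, Young's inequality \cite{Y} gives $|\int_a^b(f-f(a))\,dh|\les\|f\|_{V^p[a,b]}\|h\|_{V^p[a,b]}$. Hence
\begin{equation}\label{young}
\Big\|\int_0^{\,\cdot} f\,dh\Big\|_{V^p}\les\|f\|_{V^p}\|h\|_{V^p}\qquad\text{if } f(0)=0 .
\end{equation}
On bounded intervals $\|f\|_{V^p}\les\|f\|_{H^{1/2+\gamma}}$, by Morrey's inequality on each $[u_j,u_{j+1}]$ and H\"older's inequality. For a function on $\mathbf R^3$ at time $t$ we put
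$$
\|f\|_V=\sup_\omega\|f(\cdot,\omega)\|_{V^p(0\le u\le t/2)},\qquad
\|f\|_M=\|f\|_{L^\infty}+\sup_{\|\psi\|_{\Hp}\le1}\|f\psi\|_{\Hp}.
$$
The space $M$ is an algebra, and it acts on $\Hm$ by duality. The difference quotient formula for the $\Hp$ norm shows that $\|A(f)-A(0)\|_M\les\|f\|_M$ for Lipschitz $A$.

Given $\psi$, let $F(u,\omega)$ be $r\psi$ times a cutoff in $r/t$ that equals $1$ on $[1/4,2]$ and is compactly supported in $(0,\infty)$. Interpolation between $L^2$ and $\dot H^1$, with Hardy's inequality, gives
\begin{equation}\label{polar}
\|F\|_{L^2_\omega\Hp_u}+t^{-1/2}\|F\|_{L^2_uH^{1/2}_\omega}\les\|\psi\|_{\Hp(\mathbf R^3)} .
\end{equation}
The reverse inequality holds if $\psi$ is supported in $t/4\le r\le2t$. If $\mathcal I$ is an interval of length $1\les\ell\les t$, then splitting the Fourier transform at $1/\ell$ gives
\begin{equation}\label{loghardy}
\ell^{-1/2}\|F\|_{L^2(\mathcal I)}\les(\log t)^{1/2}\big(\|F\|_{\Hp(\mathbf R)}+t^{-1/2}\|F\|_{L^2(\mathbf R)}\big).
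\end{equation}

\begin{lemma}\label{mult}
Let $b(u,\omega)$ be Lipschitz and supported in $|u|\le t^{1/2}$, with $\|b(\cdot,\omega)\|_{V^2}\le a$ and $|\nabla_\omega b|\le at^{1/5}$.

(i) If $|\pa_ub|\le at^{1/5}$, then $\|b\|_M\les a\log^2t$.

(ii) Suppose that $b(\cdot,\omega)$ is supported in an interval $\mathcal I(\omega)$ of length $\ell(\omega)$, and that $|\pa_ub|\le ae^\Lambda/\ell$ with $\Lambda\ge1$. If for each $\omega$ the function $\psi$ vanishes on one side of some point of $\mathcal I(\omega)$, then $\|b\psi\|_{\Hp}\les a\Lambda\|\psi\|_{\Hp}$.
\end{lemma}
\begin{proof}
We estimate the left side of \eqref{polar} for $bF$. The angular part is bounded by
$$
at^{-1/2}\|F\|_{L^2_uH^{1/2}_\omega}+at^{1/5-1/2}\|F\|_{L^2(|u|\le t^{1/2})}\les a\|\psi\|_{\Hp},
$$
using \eqref{loghardy}. For the radial part, we claim that under the assumptions on $b$ in (ii), for each $\omega$,
\begin{equation}\label{oned}
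\|bF\|_{\Hp(\mathbf R)}\les a\Lambda\big(\|F\|_{\Hp(\mathbf R)}+\ell^{-1/2}\|F\|_{L^2(\mathcal I)}\big).
\end{equation}
After scaling to $\ell=1$ and cutting off $F$ near $\mathcal I$, we may replace the parenthesis by $\|F\|_{H^{1/2}}$. We have $\|b(\cdot+h)-b\|_{L^2}^2\le|h|a^2$ and $\|b'\|_{L^2}\le ae^\Lambda$. So the Littlewood--Paley pieces satisfy $2^k\|P_kb\|_{L^2}^2\les a^2\min(1,2^{-k}e^{2\Lambda})$ for $k\ge0$. Also $\|P_{\le k}F\|_{L^\infty}^2\les(k+1)\|F\|_{H^{1/2}}^2$. The paraproduct decomposition now gives
$$
\|bF\|_{H^{1/2}}^2\les\|b\|_{L^\infty}^2\|F\|_{H^{1/2}}^2+\sum_k2^k\|P_kb\|_{L^2}^2\|P_{\le k}F\|_{L^\infty}^2\les a^2\Lambda^2\|F\|^2_{H^{1/2}},
$$
which is \eqref{oned}. In case (ii), $F$ vanishes on an interval of length $\ell$ within distance $\ell$ of $\mathcal I$. The difference quotient formula then gives $\ell^{-1/2}\|F\|_{L^2(\mathcal I)}\les\|F\|_{\Hp}$. In case (i) take $\ell=2t^{1/2}$ and $\Lambda=2\log t$, and use \eqref{loghardy}.
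\end{proof}

For dyadic $1\le Q\le t/4$ let $\chi_Q=\chi(u/Q)-\chi(2u/Q)$. On $u\ge1$ let $\chi_{\rm in}=1-\sum\chi_Q$, which is supported in $u\ge t/8$. For $f$ supported in $u\ge1$ define
$$
\|f\|_W=\log t\,\Big(\sum_Q\|(\chi_Qf)(Qv,\omega)\|_{H^{1/2+\gamma}_vH^{1+\gamma}_\omega}+\|(\chi_{\rm in}f)(ty)\|_{H^{3/2+\gamma}_y}\Big).
$$

\begin{lemma}\label{Wlemma}
We have $\|f\|_M+\|f\|_V\les\|f\|_W$. For $1\le Q\le t/3$,
\begin{equation}\label{far}
\|(1-\chi(u/Q))c_\alpha^Z\|_M\les Q^{-1}\log t,\qquad \|(1-\chi(u/Q))\pa f\|_W\les Q^{-1}\sum_Z\|Zf\|_W .
\end{equation}
\end{lemma}
\begin{proof}
The rescaled $\chi_Qf$ lies in $L^\infty_\omega H^{1/2+\gamma}_v$ and in $L^\infty_vH^{1+\gamma}_\omega$. The first space controls the $p$-variation. Since $H^{1/2+\gamma}(\mathbf R)$ multiplies $H^{1/2}(\mathbf R)$ and $H^{1+\gamma}(\mathbf S^2)$ multiplies $H^{1/2}(\mathbf S^2)$, the bound in $M$ follows from \eqref{polar} and \eqref{loghardy}. For the interior piece, $M$ is dilation invariant, $H^{3/2+\gamma}(\mathbf R^3)\subset M$, and the traces of $H^{3/2+\gamma}$ on lines lie in $H^{1/2+\gamma}$. Finally, \eqref{far} follows from \eqref{paZ}, since where $u\sim Q'$ all rescaled derivatives of $c_\alpha^Z$ are $O(1/Q')$.
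\end{proof}

The next lemma is a fractional form of the Klainerman--Sobolev inequality.

\begin{lemma}\label{KS}
Let $T\ge8$, $4\le t\le T$ and $\nu\ge1$, and let $f$ be supported in $u\ge1$. Suppose that $\|f\|_{\Hp}\le a$ and $\|Z^If\|_{\Hp}\le a\nu^N$, $|I|\le N$, at all times in $[4,T]\cap[3t/4,4t/3]$. Then
$$
\|Z^If(t)\|_W\les a\,t^{-1}\log^3t\ \nu^{|I|+1+2\gamma},\qquad |I|\le N-3 .
$$
\end{lemma}
\begin{proof}
Denote time by $t'$. Near the support of $\chi_Q$ use the coordinates $(\log t',u/Q,\omega)$ and the norm $\mathcal B=L^2_\omega H^{1/2}_v$. Near the support of $\chi_{\rm in}$ use $(\log t',x/t')$ and $\mathcal B=H^{1/2}_y$. In each case the coordinate fields and the $Z$ are combinations of each other, with coefficients bounded uniformly in $C^\infty$.

Let $F$ be $tf$ times a slightly larger cutoff in the spatial coordinates. By \eqref{polar} and \eqref{loghardy}, or by scaling in the interior, $\|F\|_{\mathcal B}\les a'=a\log t$. In the same way the coordinate derivatives of $F$ of order at most $N$ have norm $\les a'\nu^N$. This holds on an interval of $\log t'$ of length $\gtrsim1$.

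Let $F_j$ be the part of $F$ with spatial frequency $2^j$. The $k$th derivative of $F_j$ in $\log t'$ has norm $\les a'\nu^k$ if $2^j\le\nu$, by the Landau--Kolmogorov inequality. It has norm $\les a'\nu^N2^{j(k-N)}$ if $2^j>\nu$. Sum over $j$. It follows that each derivative of $F$ of order at most $|I|$ has $1+2\gamma$ further spatial derivatives in $\mathcal B$, with norm $\les a'\nu^{|I|+1+2\gamma}$. This controls the corresponding term of the $W$ norm, and there are $O(\log t)$ terms.
\end{proof}

\section{The weak decay estimates}\label{weaksec}
Let $k\in C_c^\infty(|x|<1)$ have integral $1$ and vanishing moments of orders $1,2,3$. For $\mu\ge1$, let $\phi_\mu$ be the solution whose data at $t=4$ are the given data convolved with $\mu^3k(\mu x)$. Put
$$
\|\psi\|_{\cH}=\|\psi\|_{\Hp}+\|\pa_t\psi\|_{\Hm}.
$$
At $t=4$ we have
\begin{equation}\label{data}
\|\pa\phi_\mu\|_{H^{s'-1}}\les\ve\mu^{s'-s}\quad(s'\ge s),\qquad \|\mu\pa_\mu\phi_\mu\|_{\cH}\les\ve\mu^{-2-\sigma}.
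\end{equation}
Fix $\mu_1\ge1$ and $T\ge8$. In Sections \ref{weaksec}--\ref{nonlinear} we assume that the $\phi_\mu$, $1\le\mu\le\mu_1$, exist on $[4,T]$ and satisfy
\begin{equation}\label{boot}
\|Z^I\phi_\mu\|_{\cH}\le\delta t^\eta\mu^{(|I|-2)_+}\quad(|I|\le N),\qquad
\|\mu\pa_\mu\phi_\mu\|_{\cH}\le\delta t^\eta\mu^{-2-\sigma},
\end{equation}
where $\delta$ is sufficiently small.

\begin{lemma}
For $1\le\nu\le\mu\le\mu_1$ and $|I|\le9$,
\begin{align}
\|Z^I\phi_\mu\|_W&\les\delta t^{-1+2\eta}\mu^{(|I|-1)_+},\label{weak}\\
\|Z^I(\phi_\mu-\phi_\nu)\|_W&\les\delta t^{-1+2\eta}\nu^{-2\gamma}\mu^{(|I|-1)_+}.\label{diff}
\end{align}
If $\nu\le t^{1/100}$, the error $R$ in \eqref{DU} for $\phi_\nu$ satisfies
\begin{equation}\label{error}
\int_0^{t^{1/2}}|Y^IR|\,du\les\delta t^{-1/4}\nu^{(|I|-1)_+},\qquad |I|\le7 .
\end{equation}
\end{lemma}
\begin{proof}
Let $\mu\le\mu'\le2\mu$. By \eqref{boot}, Lemma \ref{KS} applies to $\phi_{\mu'}-\phi_\mu$ with $a=C\delta t^\eta\mu^{-2-\sigma}$ and with frequency parameter $\mu^{1+\sigma/N}$. The resulting power of $\mu$ is
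$$
-2-\sigma+(1+\sigma/N)(|I|+1+2\gamma)\le|I|-1+2\gamma-\sigma/N=|I|-1-2\gamma .
$$
Dyadic summation gives \eqref{diff}. Adding Lemma \ref{KS} for the solution with $\mu=1$ gives \eqref{weak}. Hence $|Y^IR|\les\delta t^{-1+6\eta}\nu^{|I|+1}$, and \eqref{error} follows.
\end{proof}

\section{The sharp decay estimates for the nonlinear problem}
\subsection{The radial characteristics and the first order derivatives}\label{firstorder}
Fix $\mu$ and write $\phi=\phi_\mu$. For $2^{100j}\le t<2^{100(j+1)}$ let $\bar\phi=\phi_{\min(\mu,2^j)}$, and define $\bar\Phi,\bar U$ accordingly. Derivatives are taken separately on each of these time intervals. By \eqref{diff},
\begin{equation}\label{bar}
\|\phi-\bar\phi\|_W+\|\pa(\phi-\bar\phi)\|_W\les\delta t^{-1-c_0},
\end{equation}
and the jumps of $\pa\bar\phi$ obey the same bound. With \eqref{frame}, \eqref{far} and \eqref{weak} this gives, for $t\ge625$,
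\begin{equation}\label{paphi}
\big\|\pa_\alpha\phi-t^{-1}\hat\omega_\alpha\chi(u/t^{1/4})\bar U\big\|_W\les\delta t^{-1-c_0}.
\end{equation}

Given $t_*\ge625$, define the radial characteristics $u=X(t,\rho,\omega)$, $t\ge t_*$, by
$$
t\,\pa_tX=G\cdot\bar\Phi(t,X,\omega),\qquad X(t_*,\rho,\omega)=\rho .
$$
By \eqref{weak}, a characteristic moves by at most $t^{2\eta}$ up to time $t$. Let $U_*=\chi(u/t_*^{1/4})\bar U(t_*)$. Let $U^*$ be this profile transported along the characteristics, that is $U^*(t,X,\omega)=U_*(\rho,\omega)$.

\begin{prop}\label{sharp}
For $t\ge t_*$ we have $\|\bar U(t)-U^*(t)\|_V\les\delta t_*^{-c_0}$. For all $t$,
\begin{equation}\label{sharpest}
\|U\|_V+\|\bar U\|_V\les\delta,\qquad |\pa\phi|\les\delta/t .
\end{equation}
\end{prop}
\begin{proof}
Let $e(t)=\|\bar U(t)-U^*(t)\|_V$. By \eqref{far} and \eqref{weak}, $e(t_*)\les\delta t_*^{-c_0}$. Let $t_*\le t\le t'\le t^2$, and split the $u$ interval at the characteristic through $u=4t^{1/4}$ at time $t$. Up to time $t'$ this characteristic stays in $[3t^{1/4},5t^{1/4}]\subset[0,t^{1/2}]$.

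For smaller $u$, we write $\bar U-U^*$ as a function of $\rho$, which does not change its $p$-variation. It then changes only through the error in \eqref{DU} and the jumps. By \eqref{error} and \eqref{bar}, these have total size $O(\delta t^{-c_0})$ in $V^p$. For larger $u$, $U^*$ vanishes, and by \eqref{far} the $p$-variation of $\bar U(t')$ is $O(\delta t^{4\eta-1/4})$.

Hence $e(t')\le e(t)+C\delta t^{-c_0}$. Summing over the times $t_*^{2^j}$ proves the first claim. Take $t_*=625$ and use \eqref{weak} for $t\le t_*$ to get $\|\bar U\|_V\les\delta$. The rest follows from \eqref{bar} and \eqref{paphi}.
\end{proof}

Differentiating the equation for $X$ gives
\begin{equation}\label{Xrho}
t\pa_t\log X_\rho=G\cdot\bar U,\qquad t^{-\eta/2}\le X_\rho\le t^{\eta/2},\qquad |\nabla_\omega X|\le t^{3\eta},
\end{equation}
for characteristics that stay in $u\le t/2$. Here we used \eqref{sharpest} and $|\nabla_\omega(G\cdot\bar\Phi)|\les\delta t^{2\eta}$.

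\subsection{The decay estimates for more vector fields}
\begin{prop}\label{improved}
There is an absolute constant $C_1$, independent of $\beta$, such that with $\eta_0=C_1\beta\eta+\kappa$
\begin{align}
\|\chi(u/t^{\beta/6})Z^I\phi_\mu\|_M&\les\delta t^{-1+\eta_0}\mu^{(|I|-1)_+},&& |I|\le7,\label{imp1}\\
\|\pa Z^K\phi_\mu\|_M&\les\delta t^{-1+\eta_0}\mu^{|K|},&& |K|\le6.\label{imp2}
\end{align}
\end{prop}
\begin{proof}
The second estimate follows from the first, \eqref{far} and \eqref{weak}. For bounded $t$ the first is contained in \eqref{weak}, so let $t$ be large. Put $t_0=t^\beta$ and $\nu=\min(\mu,t_0^{1/100})$. By \eqref{diff} it suffices to prove \eqref{imp1} for $\phi_\nu$.

Consider the characteristics of $\phi_\nu$ for times $\tau\in[t_0,t]$. The one starting at $u=t_0^{1/4}$ stays in $[2t^{\beta/6},\tau^{1/2}]$. Let $\|\cdot\|$ be the supremum over $\omega$ of the $V^p$ norm between $u=0$ and this characteristic. Since $\pa_uD=D\pa_u+(G\cdot U)\pa_u$, integrating \eqref{DPsi} from $u=0$ gives
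$$
D\Psi_I=\int_0^u(G\cdot U)\,d\Psi_I+\sum c_{JK}\int_0^u\Psi_J\,d(\pa_u\Psi_K)+\int_0^uR_I\,du .
$$
We integrate this along the characteristics, and use \eqref{young}, \eqref{weak}, \eqref{error} and \eqref{sharpest} for $\phi_\nu$. This yields
$$
\|\Psi_I(\tau)\|\les\delta t_0^{2\eta}\nu^{(|I|-1)_+}+\int_{t_0}^\tau\Big(\delta\|\Psi_I\|+\sum\|\Psi_J\|\,\|\pa_u\Psi_K\|\Big)\frac{d\tau'}{\tau'} .
$$

Let $P_{n,k}(\tau)$ be the supremum over $[t_0,\tau]$ of $\nu^{-(|I|-1)_+}\|\Psi_I\|$, for $|I|\le n$ and $z(I)\le k$. Set $P_{n,-1}=0$. In every term $(|J|-1)_++|K|\le(|I|-1)_+$, so the powers of $\nu$ match.

If $K$ is empty or $Y^J=\pa_u$, one factor is $U$ and the term contributes $\delta P_{n,k}$. There are no other terms when $n\le1$, so Gronwall's lemma gives $P_{1,1}\les\delta t_0^{2\eta}t^{C\delta}$. For $n\ge2$, the remaining terms have $|J|\le n-1$, and either $|K|+1\le n-1$ or $z(K)<k$. Therefore
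$$
P_{n,k}(\tau)\les\delta t_0^{2\eta}+\int_{t_0}^\tau\big(\delta P_{n,k}+P_{n-1,n-1}(P_{n,k-1}+P_{n-1,n-1})\big)\frac{d\tau'}{\tau'} .
$$
We use Gronwall's lemma, the inequality $\delta\log t\le t^\delta$, and induction on $n$ and then on $k$. The result is $P_{7,7}(t)\les\delta t_0^{C_1\eta}t^{C\delta}$ with an absolute $C_1$.

Expressing $Z^I$ through the $Y^J$, we find that $\chi(u/t^{\beta/6})Z^I\phi_\nu$ has $V$ norm at most $a=C\delta t^{-1+C_1\beta\eta+C\delta}\nu^{(|I|-1)_+}$. By \eqref{weak}, its derivatives in $u$ and $\omega$ are bounded by $at^{1/5}$. Lemma \ref{mult}(i) now gives \eqref{imp1}.
\end{proof}

\section{Energy estimates for the linearized equation}\label{linear}
Let $\phi=\phi_\mu$ and $g=g(\phi)$. We call a matrix valued function {\it admissible} if it has the form $A\pa\phi+e$, where $A$ is a constant linear map and $\|e\|_M\les\delta/t$. We consider operators on vector valued functions of the form
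\begin{equation}\label{Lform}
\cL\psi=b^\alpha\pa_\alpha\psi+\pa_i(\tilde b^i\psi)+B\psi,\qquad b^\alpha,\tilde b^i\ \text{admissible},\quad\|B\|_{L^3}\les\delta/t .
\end{equation}

\begin{prop}\label{linprop}
If $\Boxr_g\psi=\cL\psi+F$, then for $4\le t\le T$
$$
\|\psi(t)\|_{\cH}\les t^\kappa\Big(\|\psi(4)\|_{\cH}+\int_4^t\|F\|_{\Hm}\,d\tau\Big).
$$
\end{prop}

The potential $\psi\mapsto(H'(\phi)\psi)^{\alpha\beta}\pa_\alpha\pa_\beta\phi$ of the linearized equation has the form \eqref{Lform}. Indeed, since $H^{00}=0$, it is a sum of terms
$$
(H'\psi)\,\pa_i\pa_\beta\phi=\pa_i\big(H'\psi\,\pa_\beta\phi\big)-H'\pa_i\psi\,\pa_\beta\phi-H''\psi\,\pa_i\phi\,\pa_\beta\phi .
$$
By \eqref{weak}, $H'(\phi)\pa\phi$ is admissible. By \eqref{paZ}, $|\pa\phi|\les\delta t^{-1+2\eta}u^{-1}$, so $\|(\pa\phi)^2\|_{L^3}\les\delta^2t^{-4/3+4\eta}$. Note also that $\|B\psi\|_{\Hm}\les\|B\|_{L^3}\|\psi\|_{\Hp}$.

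\subsection{The equation in divergence form}
Since $\pa g$ is admissible, we may replace $\Boxr_g$ by $P=\pa_\alpha g^{\alpha\beta}\pa_\beta$. With $\pi=\pa_t\psi-g^{0i}\pa_i\psi$ and $h^{ij}=g^{ij}+g^{0i}g^{0j}$,
$$
P\psi=-\pa_t\pi+\pa_i(g^{0i}\pi+h^{ij}\pa_j\psi).
$$
If $P\psi=0$, the energy $\int\pi^2+h^{ij}\pa_i\psi\,\pa_j\psi\,dx$ has logarithmic derivative $O(\|\pa g\|_{L^\infty})=O(\delta/t)$. So the flow between times $t_1<t_2$ has norm $\les(t_2/t_1)^{C\delta}$ on $\dot H^1\times L^2$, in both directions. The form $\int\psi\pi'-\pi\psi'\,dx$ is conserved for pairs of solutions. Hence the same bound holds on $L^2\times\dot H^{-1}$, and by interpolation on $\Hp\times\Hm$ (compare \cite{W}). The last norm of $(\psi,\pi)$ is equivalent to $\|\psi\|_{\cH}$, because $\|H\|_M\les\delta$.

On an interval $[t_1,t_2]$ put
$$
\|\psi\|_{\mathcal X}=\sup_t t^{-\kappa/3}\|\psi\|_{\cH},\qquad \|F\|_{\mathcal Y}=\int_{t_1}^{t_2} t^{-\kappa/3}\|F\|_{\Hm}\,dt .
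$$
Suppose that $\cL'(t)$ are operators, not necessarily local, with $\|\cL'\psi\|_{\Hm}\les\delta t^{-1}\|\psi\|_{\cH}$. Then $P\psi=\cL'\psi+F$ can be solved by iteration, and Gronwall's lemma gives
\begin{equation}\label{basic}
\|\psi\|_{\mathcal X}\les t_1^{-\kappa/3}\|\psi(t_1)\|_{\cH}+\|F\|_{\mathcal Y}.
\end{equation}
We will show that for the operator $\cL$, when $t_1=t_2^{1/2}$ and $t_2$ exceeds a constant $T_0$,
\begin{equation}\label{window}
\|\psi\|_{\mathcal X}\le t_2^{\kappa/3}\big(t_1^{-\kappa/3}\|\psi(t_1)\|_{\cH}+\|F\|_{\mathcal Y}\big).
\end{equation}
This implies Proposition \ref{linprop}. Apply \eqref{window} with $t_2=t,t^{1/2},t^{1/4},\dots$, which loses at most $t^{2\kappa/3}$ in all. On $[4,T_0]$ use \eqref{weak} and Gronwall's lemma.

\subsection{Construction of the slabs}
From now on $t\in[t_1,t_2]$ and $t_2$ is large. Put
$$
\lambda=\log t_2,\qquad t_*=\lambda^{3/c_0},\qquad \zeta(t)=t_2^{-c_0/2}t^{c_0/4},
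$$
so that $t^{-3c_0/4}\le\zeta\le t^{-c_0/4}$. We use $X$, $U_*$ and $U^*$ from Section \ref{firstorder} with this $t_*$. By \eqref{weak} and \eqref{sharpest},
$$
\|U_*\|_V\les\delta,\qquad |\pa_uU_*|+\|\nabla_\omega U_*\|_V\les\delta t_* .
$$
The function
$$
\mathfrak m(\rho,\omega)=\delta^{-p}\|U_*(\cdot,\omega)\|^p_{V^p[0,\rho]}+t_*^{-1/2}\rho
$$
is therefore Lipschitz with constant $O(t_*)$. Its first term is bounded, and $\pa_\rho\mathfrak m\ge t_*^{-1/2}$. Define $\rho_n(\omega)$ by $\mathfrak m(\rho_n,\omega)=n\lambda^{-p/2}$ for $0\le n\le n_*$. We choose $n_*\sim\lambda^{p/2}$ so large that $t_*^{1/2}\le\rho_{n_*}\les t_*^{1/2}$. By superadditivity,
\begin{equation}\label{smallvar}
\|U_*(\cdot,\omega)\|_{V^p[\rho_{n-1},\rho_n]}\le\delta\lambda^{-1/2}.
\end{equation}
Both $(\rho_n-\rho_{n-1})^{-1}$ and $|\nabla_\omega\rho_n|$ are bounded by powers of $\lambda$. Let
$$
y_n=X(t,\rho_n(\omega),\omega)-\zeta(t),\qquad \cO_n=\{u\ge y_n\},\qquad \widetilde U(t,u,\omega)=U^*(t,u+\zeta,\omega).
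$$
Then $\widetilde U$ is supported in $y_0<u<y_{n_*}$. By \eqref{Xrho}, with $\ell_n=y_n-y_{n-1}$,
\begin{equation}\label{rough}
|y_n|\le t^{1/4},\quad \ell_n\ge t^{-\eta},\quad|\nabla_\omega y_n|\le t^{4\eta},\quad|\pa_u\widetilde U|+|\nabla_\omega\widetilde U|\le\delta t^{5\eta}.
\end{equation}

\begin{lemma}\label{causal}
No future directed causal curve of $g$ leaves $\cO_n$ during $[t_1,t_2]$.
\end{lemma}
\begin{proof}
Let $w=u-y_n$. We have $\pa_ty_n=G\cdot\bar\phi(t,y_n+\zeta,\omega)-\zeta'=O(t^{-1+2\eta})$. On $w=0$, by \eqref{rough}, \eqref{bar} and \eqref{sharpest},
$$
g^{\alpha\beta}\pa_\alpha w\,\pa_\beta w=2(\pa_ty_n-G\cdot\phi)+O(t^{-3/2})\le-\frac{c_0\zeta}{2t}+\frac{C\delta\zeta}{t}+Ct^{-1-c_0}\le-\frac{c_0\zeta}{4t}.
$$
So near $w=0$ the gradient of the Lipschitz function $w$ is almost everywhere uniformly timelike, with the same orientation as $dt$. Hence $w$ increases along future directed causal curves there.
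\end{proof}

\begin{lemma}\label{split}
We have $\cL=\cL_0+\cL_1$, where $\cL_0$ is a differential operator and $\cL_1$ has the form \eqref{Lform} with $B=0$ and coefficients $t^{-1}A(\omega)\widetilde U$, $A$ smooth. Moreover
$$
\|\cL_0\psi\|_{\Hm}\les\delta t^{-1}\|\psi\|_{\cH},\qquad\|\cL_1\psi\|_{\Hm}\les\delta\lambda^2t^{-1}\|\psi\|_{\cH}.
$$
\end{lemma}
\begin{proof}
Lemma \ref{mult}(i) gives $\|\widetilde U\|_M\les\delta\lambda^2$. By \eqref{paphi} it remains to show that $b=\chi(u/t^{1/4})\bar U-\widetilde U$ satisfies $\|b\|_M\les\delta$. Proposition \ref{sharp} gives $\|\bar U-U^*\|_V\les\delta\lambda^{-3}$. The difference $U^*-\widetilde U$ is $O(\delta)$ in $V^p$, and $O(\delta t^{-c_0/8})$ in $L^\infty$ by \eqref{rough}. Since $p<2$, it is $O(\delta\lambda^{-3})$ in $V^2$. The derivatives of $b$ in $u$ and $\omega$ are $O(\delta t^{1/50})$. So Lemma \ref{mult}(i) applies with $a=C\delta\lambda^{-3}$.
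\end{proof}

\subsection{The estimate in one slab}
Define $\Pi_nf=0$ in $\cO_n$, and
$$
\Pi_nf(u,\omega)=f(u,\omega)-\chi\big(8(y_n-u)/t\big)f(2y_n-u,\omega),\qquad u<y_n .
$$
By \eqref{rough} and Hardy's inequality, $\Pi_n$ is uniformly bounded on $L^2$ and on $\dot H^1$, hence on $\Hp$. So its adjoint $\Pi_n^*$ is bounded on $\Hm$. Since $\Pi_nf=f$ when $f$ vanishes in $\cO_n$, the distribution $F-\Pi_n^*F$ is always supported in $\cO_n$.

\begin{lemma}\label{slab}
If $\psi$ and $\pa_t\psi$ are supported in $\cO_{n-1}$, then $\|\Pi_n^*\cL_1\psi\|_{\Hm}\les\delta t^{-1}\|\psi\|_{\cH}$.
\end{lemma}
\begin{proof}
We must bound $\langle\cL_1\psi,f\rangle$ for $f\in\Hp$ vanishing in $\cO_n$. An element of $\Hm$ supported in $\cO_j$ annihilates every $\Hp$ function that vanishes in $\cO_j$, as one sees by dilating the function slightly. So the pairing depends only on the values of $\widetilde U$ in the slab $y_{n-1}\le u\le y_n$.

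Let $\vartheta$ be the piecewise linear function of $u$ that equals $1$ on the slab and $0$ at distance $\ge\ell_n$ from it. Let $u'$ be the point of $[y_{n-1},y_n]$ nearest to $u$. We replace $\widetilde U$ by $b_1+b_2$, where
$$
b_1=\vartheta\,\widetilde U(y_{n-1},\omega),\qquad b_2=\vartheta\,\big(\widetilde U(u',\omega)-\widetilde U(y_{n-1},\omega)\big).
$$
Both are supported in an interval of length $3\ell_n$, and have angular derivatives $O(\delta t^{10\eta})$ by \eqref{rough}. The function $b_1$ satisfies the assumptions of Lemma \ref{mult}(ii) with $a=C\delta$ and $\Lambda=1$.

By \eqref{smallvar}, $b_2$ has $V^2$ norm $O(\delta\lambda^{-1/2})$. By \eqref{smallvar} and Proposition \ref{sharp}, the oscillation of $\bar U$ between the characteristics with labels $\rho_{n-1}$ and $\rho_n$ is $O(\delta\lambda^{-1/2})$ at all times after $t_*$. Integrating the first identity in \eqref{Xrho}, we find $\max X_\rho/\min X_\rho\le e^{C\lambda^{1/2}}$ on $[\rho_{n-1},\rho_n]$. Hence in the slab
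$$
\ell_n|\pa_u\widetilde U|\le(\rho_n-\rho_{n-1})\,\frac{\max X_\rho}{\min X_\rho}\,\sup|\pa_uU_*|\les\delta t_*^2e^{C\lambda^{1/2}} .
$$
So $b_2$ satisfies the assumptions of Lemma \ref{mult}(ii) with $a=C\delta\lambda^{-1/2}$ and $\Lambda=C\lambda^{1/2}$. In both cases $a\Lambda\les\delta$.

Each of $f$ and $\psi$ vanishes on one side of the slab. With $b=A(\omega)(b_1+b_2)$ we therefore get
$$
|\langle b\,\pa\psi,f\rangle|+|\langle\pa_i(b\psi),f\rangle|\les\|\psi\|_{\cH}\|b^Tf\|_{\Hp}+\|b\psi\|_{\Hp}\|f\|_{\Hp}\les\delta\|\psi\|_{\cH}\|f\|_{\Hp}.\qedhere
$$
\end{proof}

\subsection{Proof of \eqref{window}}
Let $\psi_0$ solve $P\psi_0=\cL_0\psi_0+F$ with the data of $\psi$ at $t_1$. Then $F_0=\cL_1\psi_0$ is supported in $\cO_0$. For $1\le n\le n_*$, given $F_{n-1}$ supported in $\cO_{n-1}$, solve with vanishing data
$$
P\psi_n=\cL_0\psi_n+\Pi_n^*\cL_1\psi_n+F_{n-1},\qquad\text{and put}\quad F_n=(1-\Pi_n^*)\cL_1\psi_n .
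$$
The operators $\cL_0$ and $\Pi_n^*\cL_1$ preserve support in $\cO_{n-1}$. By Lemma \ref{causal}, so does the solution operator of $P$. The iteration therefore takes place among functions supported in $\cO_{n-1}$, where Lemma \ref{slab} applies. By \eqref{basic} and Lemma \ref{split},
$$
\|\psi_n\|_{\mathcal X}\les\|F_{n-1}\|_{\mathcal Y},\qquad\|F_n\|_{\mathcal Y}\les\lambda^3\|\psi_n\|_{\mathcal X},
$$
and $F_n$ is supported in $\cO_n$. Finally solve $P\psi_{n_*+1}=\cL_0\psi_{n_*+1}+F_{n_*}$ with vanishing data. This solution is supported in $\cO_{n_*}$, so $\cL_1\psi_{n_*+1}=0$.

We have $(P-\cL)\psi_0=F-F_0$ and $(P-\cL)\psi_n=F_{n-1}-F_n$, with $F_{n_*+1}=0$. By uniqueness, $\psi=\sum\psi_n$. So \eqref{window} holds with the constant
$$
(C\lambda^3)^{n_*+2}\le\exp(C\lambda^{p/2}\log\lambda).
$$
Since $p<2$, this is at most $e^{\kappa\lambda/3}=t_2^{\kappa/3}$ for large $t_2$. Proposition \ref{linprop} is proved.

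\section{Energy estimates for the nonlinear problem}\label{nonlinear}
We now fix $\beta=1/(200C_1)$, where we may assume $C_1\ge1$. Write $\phi=\phi_\mu$. Let $E_{n,k}(t)$ be the supremum over $[4,t]$ of $\mu^{-(|I|-2)_+}\|Z^I\phi\|_{\cH}$, for $|I|\le n$ and $z(I)\le k$. It is zero if an index is negative.

\begin{prop}\label{energy}
If $E_{N,N}(4)\les\ve$, then $E_{N,N}(t)\les(\ve+\delta^2)t^\eta$.
\end{prop}
\begin{proof}
Let $\psi$ be the vector of all $\mu^{-(|I|-2)_+}Z^I\phi$ with $|I|\le n$, $z(I)\le k$. Two kinds of terms in the first sum of \eqref{commute} have the form $\cL\psi$. One is the potential $(H'(\phi)Z^I\phi)\pa^2\phi$. The others are the terms $(\pa H)\,\pa(\pa Z^K\phi)$ with $|K|=|I|-1$. We claim that the remaining terms, normalized in the same way, form a vector $F$ with
\begin{equation}\label{source}
\|F\|_{\Hm}\les\delta t^{-1+\eta_0}(E_{n,k-1}+E_{n-1,n-1})+\delta^2t^{-1-\beta/12}.
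\end{equation}
These terms have the form
$$
A(\phi)\,Z^{J_1}\phi\cdots Z^{J_j}\phi\ \pa^2Z^K\phi,\qquad \sum|J_i|+|K|\le|I|,\quad |J_i|<|I|,\quad |K|<|I|,
$$
where $j\ge1$, $\|A(\phi)\|_M\les1$, and the $J_i$ are nonempty if $j\ge2$.

{\bf Case 1: all $|J_i|\le7$.} We put the last factor in $\Hm$, where it is bounded by $\|\pa Z^K\phi\|_{\cH}$, and the other factors in $M$. The total power of $\mu$ is
$$
\sum(|J_i|-1)_++(|K|-1)_+\le(|I|-2)_+ .
$$
If $j\ge2$, then \eqref{weak} and \eqref{boot} give the bound $\delta^3t^{-2+5\eta}$.

If $j=1$, we insert the cutoff $\chi=\chi(u/t^{\beta/6})$. By \eqref{paZ} and \eqref{far},
$$
\|(1-\chi)\pa^2Z^K\phi\|_{\Hm}\les t^{-\beta/6}\log t\sum_{|K'|\le|K|+1}\|Z^{K'}\phi\|_{\cH}.
$$
So the part with $1-\chi$ contributes $\delta^2t^{-1-\beta/6+4\eta}$. For the part with $\chi$ we use \eqref{imp1}. If $|K|+1<n$, the last factor is controlled by $E_{n-1,n-1}$. If $|K|+1=n$, then either the term comes from the second sum in \eqref{commute} or $Z^{J_1}$ is a single field other than a translation. In both cases $z(K)<k$, and the last factor is controlled by $E_{n,k-1}$.

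{\bf Case 2: $|J_1|\ge8$.} Now $|K|$ and the other $|J_i|$ are at most $4$. We put $Z^{J_1}\phi$ in $\Hp$, where it is bounded by $\mu^{|J_1|-2}E_{n-1,n-1}$. Let $w=\pa Z^K\phi$. Since $f\pa_iw=\pa_i(fw)-w\pa_if$, we have
$$
\|f\pa_iw\|_{\Hm}\les\|w\|_M\|f\|_{\Hp}.
$$
For a time derivative, write $\pa_tw=t^{-1}(S+3)w-\pa_i(x^iw/t)$. As $w$ is supported in $r\le t$, the first term has $L^3$ norm $\les\|w\|_{L^\infty}+\|Sw\|_{L^\infty}$. Hence
$$
\|f\pa_tw\|_{\Hm}\les(\|w\|_M+\|Sw\|_{L^\infty})\|f\|_{\Hp}.
$$
By \eqref{imp2} these two factors are $O(\delta t^{-1+\eta_0}\mu^{|K|})$ and $O(\delta t^{-1+\eta_0}\mu^{|K|+1})$ respectively. We need the second only for $\pa_t^2Z^K\phi$. This occurs only in the second sum of \eqref{commute}, where $\sum|J_i|+|K|\le|I|-1$. So the total power of $\mu$ is again at most $|I|-2$, and \eqref{source} is proved.

Proposition \ref{linprop} now gives
$$
E_{n,k}(t)\les t^\kappa(\ve+\delta^2)+t^{\kappa+\eta_0}\big(E_{n,k-1}(t)+E_{n-1,n-1}(t)\big).
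$$
There are fewer than $100$ pairs $k\le n\le N$. By induction, $E_{N,N}\les(\ve+\delta^2)t^{100(\kappa+\eta_0)}$, and $100(\kappa+\eta_0)=200\kappa+100C_1\beta\eta=\eta$.
\end{proof}

\section{The continuity argument}
We first check that \eqref{boot} holds on $[4,8]$ with $\delta=C\ve$. The solutions exist there by the local theory, and
$$
\|\pa^\alpha\phi_\mu\|_{H^{s-2}}\les\ve\mu^{(|\alpha|-2)_+},\qquad\|\pa^\alpha\phi_\mu\|_{H^{-1/2}}\les\ve\mu^{(|\alpha|-3)_+}.
$$
With at most one time derivative, this follows from \eqref{classical} and \eqref{data}. The general case follows by induction on the number of time derivatives, using the equation and the fact that $H^{s-1}$ multiplies $H^{s-2}$ and $H^{-1/2}$. Since the supports are bounded, this gives the first part of \eqref{boot}. The function $\mu\pa_\mu\phi_\mu$ solves the linearized equation, and $\|\pa\phi_\mu\|_M\les\ve$ on $[4,8]$. So the second part follows from \eqref{data} and the proof of \eqref{basic}.

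Now let $\delta=C_*\ve$ and assume \eqref{boot} on $[4,T]$, $T\ge8$, for $1\le\mu\le\mu_1$. We apply Proposition \ref{energy} to $\phi_\mu$ and Proposition \ref{linprop} to $\mu\pa_\mu\phi_\mu$. They give \eqref{boot} with $\delta$ replaced by $C(\ve+\delta^2)$, where $C$ is independent of $C_*$, $T$ and $\mu_1$. If $C_*$ is large and then $\ve$ is small, this is at most $\delta/2$. By \eqref{sharpest} the solutions continue past $T$, and they depend smoothly on $\mu$ in the compact interval $[1,\mu_1]$. Hence \eqref{boot} holds for all $t$ and all $\mu$.

Let $\phi$ be the local $H^s$ solution with the original data. By continuous dependence, $\phi_\mu\to\phi$ in $C^1$ on compact subintervals of its lifespan. So \eqref{sharpest} and \eqref{weak} give $|\pa\phi|\les\ve/t$ and $|\phi|+|Z\phi|\les\ve t^{-1+2\eta}$. By \eqref{classical}, $\phi$ is global, satisfies the energy bound in \eqref{mainest}, and keeps any higher regularity of its data. Since $\eta$ was arbitrarily small, Theorem \ref{main} follows.

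\section{Growth of solutions below $H^{5/2}$}
We prove Theorem \ref{growth}. The equation, and the idea of cutting off a plane wave outside a domain of dependence, are from \cite{L2}, where they are used for short times. In this section $u=t-x_1$, $v=t+x_1$ and $y=(x_2,x_3)$. The equation becomes
$$
4\pa_u\pa_v\phi+4\phi\,\pa_u^2\phi=\triangle_y\phi .
$$

Fix $\theta<\theta'<5/2-s$. Let $\lambda$ be large and $a=\lambda^{\theta'-1}$. Choose $0\le f_0\in C_c^\infty((0,2))$ with $f_0\ge1$ on $[1/2,1]$, $f_0(1/2)=1$ and $f_0(1)=2$. With $f(\rho)=-af_0(\lambda\rho)$, define a function $\phi^*(u,v)$ for $v>-1$ by
$$
u=X(v,\rho)=\int_0^\rho e^{(v+1)f(\rho')}\,d\rho',\qquad\phi^*=\pa_vX .
$$
Then $\pa_u\phi^*=f(\rho)$, and $\pa_v+\phi^*\pa_u$ is the derivative at fixed $\rho$. So $\phi^*$ is a solution. It vanishes for $u\le0$, and $|\phi^*|\les a/\lambda$.

As data we take the Cauchy data of $\phi^*$ at $t=0$, multiplied by $\chi(\lambda|x_1|/2)\chi(4|y|)$. They are supported in the unit ball, and their $H^s\times H^{s-1}$ norm is $O(a\lambda^{s-3/2})$, which tends to $0$.

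The metric of $\phi^*$ is
$$
-du\,dv+\phi^*dv^2+dy^2=-X_\rho\,d\rho\,dv+dy^2,\qquad 0<X_\rho\le1 .
$$
Along a future directed causal curve, $\rho$ and $v$ are therefore nondecreasing and $|\Delta y|^2\le\Delta\rho\,\Delta v$. Let $t_\lambda=\lambda/256$, and consider a point with $t=t_\lambda$, $0\le\rho\le1/\lambda$ and $|y|\le1/8$. Its causal past meets $t=0$ within
$$
\{0\le u\le1/\lambda,\ |y|\le1/4\}\cup\{u\le0\},
$$
where our data agree with those of $\phi^*$. For any $C^2$ solution $\phi$ with our data, $\phi-\phi^*$ solves a linear wave equation with the metric of $\phi^*$ and a continuous potential. Hence $\phi=\phi^*$ in the causal past of all such points.

At time $t_\lambda$, the function $\pa_u\phi$ equals $-a$ at $\rho=1/(2\lambda)$ and $-2a$ at $\rho=1/\lambda$. In particular $t_\lambda\|\pa\phi\|_{L^\infty}\gtrsim\lambda^{\theta'}$. Between these labels $X_\rho\le e^{-a\lambda/128}$, and $|\pa_vX|\le1/2$. So the two points are at distance $d\le\lambda^{-1}e^{-\lambda^{\theta'}/128}$ in $x_1$. We apply the embedding $H^{s-1}(\mathbf R)\subset C^{s-3/2}(\mathbf R)$ for each $|y|\le1/8$ and obtain
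$$
\|\pa\phi(t_\lambda)\|_{H^{s-1}}\gtrsim a\,d^{-(s-3/2)}\ge a\exp\big((s-3/2)\lambda^{\theta'}/128\big).
$$
Since $\theta<\theta'$, both claims of Theorem \ref{growth} hold for large $\lambda$.

\end{document}
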